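\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\calo}{\mathcal O}
\newcommand{\cale}{\mathcal E}
\newcommand{\calp}{\mathcal P}
\newcommand{\cala}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ev}{ev}

\title{Hilbert functions and hyperbolicity in families of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
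The entire curves on a general member of any codimension $c$ family of hypersurfaces of large degree $d$ in $\PP^{n+1}$ are shown to impose at most $C_nc$ conditions on forms of degree $d$. This extends the polynomial Green--Griffiths--Lang and Kobayashi theorems of B\'erczi and Kirwan to special families. It also gives, for large $d$ and every $r$, the exact codimension of the Zariski closure of the set of hypersurfaces whose exceptional locus has dimension at least $r$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper measures how special a projective hypersurface has to be in order to carry many entire curves. B\'erczi and Kirwan \cite{bk} proved the Green--Griffiths--Lang (GGL) and Kobayashi conjectures in polynomial degree, for hypersurfaces outside some proper closed subset of the parameter space. We replace the full parameter space by an arbitrary subvariety, whose members may be singular, and bound the locus of entire curves in terms of its codimension. For the GGL conjecture, the lower bound for the codimension of the discarded set rises from one to a fixed fraction of the number of coefficients. For the Kobayashi conjecture in large degree $d$ we find the codimension exactly, and describe all components of the discarded set up to codimension about $d^2/2$.

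Throughout $n\ge2$. An \emph{entire curve} in a complex projective variety $X$ is a nonconstant holomorphic map $\CC\to X$, and the \emph{exceptional locus} $\Exc(X)$ is the Zariski closure of the union of their images. Thus $X$ is Brody hyperbolic when $\Exc(X)$ is empty. The two conjectures, from \cite{kob} and \cite{gg,lang}, are the following.

\begin{conjecture}[\textbf{Kobayashi}]
For $d$ large in terms of $n$, a generic hypersurface $X\subseteq\PP^{n+1}$ of degree $d$ has $\Exc(X)=\emptyset$.
\end{conjecture}

\begin{conjecture}[\textbf{Green--Griffiths--Lang}]
If $X$ is of general type, then $\Exc(X)\ne X$.
\end{conjecture}

The first was proved by Siu \cite{siu} and Brotbek \cite{brotbek}. The second was proved for generic hypersurfaces of degree at least $2^{n^5}$ by Diverio, Merker and Rousseau \cite{dmr}. B\'erczi and Kirwan lowered this to $16n^3(5n+4)$, and deduced hyperbolicity in degree $16(2n-1)^3(10n-1)$ by the method of Riedl and Yang \cite{ry}. Cadorel \cite{cadorel} later obtained polynomial bounds from Green--Griffiths jets.

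Two recent preprints of Guo, Hou and Xie are the closest to our work. In \cite{ghx1} they show that for large $n$ and $d\ge 2n$, and also for $n\ge7$ and large $d$, the non-hyperbolic hypersurfaces form a set of real Hausdorff codimension $2(d-2n+1)$. Their degree range is optimal for large $n$, but a Hausdorff estimate does not control the Zariski closure. In \cite{ghx2} they prove the GGL conjecture for surfaces, and the hyperbolicity of a generic surface of degree at least $5$ in $\PP^3$.

Let $R_d$ be the space of forms of degree $d$ on $\PP^{n+1}$, and let $X_F$ be the zero set of $F\in R_d\setminus\{0\}$. The codimension of a closed set means the least codimension of a component. Our first result is

\begin{theorem}[\textbf{Polynomial GGL theorem in large codimension}]\label{thmA}
Let $d\ge36n^4$. The space of irreducible forms of degree $d$ contains a Zariski closed subset of codimension greater than
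\[\left(\frac{d}{(4n)^7}\right)^{n+1}\]
outside which $\Exc(X_F)\ne X_F$.
\end{theorem}

By a \emph{family} we mean an irreducible locally closed subvariety $S\subseteq R_d\setminus\{0\}$. Let $\cale_S\subseteq S\times\PP^{n+1}$ be the Zariski closure of the union of all entire curves in all members of $S$. Its fibre over $F$ contains $\Exc(X_F)$. For a closed set $Z\subseteq\PP^{n+1}$, the Hilbert function $H_Z(d)=\dim R_d/(I_Z)_d$ counts the conditions that $Z$ imposes on forms of degree $d$. The main theorem is

\begin{theorem}[\textbf{Kobayashi theorem for arbitrary families}]\label{thmB}
There is a constant $C_n$ with the following property. If $d\ge36(2n-1)^4$ and $S\subseteq R_d$ is a family of codimension $c$, then the fibres $E$ of $\cale_S$ over a nonempty Zariski open subset of $S$ satisfy
\[H_E(d)\le C_n\,c .\]
This open subset can be chosen to be defined over any algebraically closed field of definition of $S$.
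\end{theorem}

For $c=0$ this is the hyperbolicity of a generic hypersurface. The inequality is optimal up to the constant: if $Z$ is covered by entire curves, the hypersurfaces containing $Z$ form a family of codimension $H_Z(d)$. The constant disappears from the following consequence. Let $\Sigma_r\subseteq R_d\setminus\{0\}$ be the Zariski closure of the set of $F$ with $\dim\Exc(X_F)\ge r$.

\begin{theorem}[\textbf{The largest components}]\label{thmC}
Let $d$ be large in terms of $n$, and let $1\le r\le n$. Then
\[\codim\Sigma_r=\binom{d+r}{r}-(r+1)(n+1-r).\]
The hypersurfaces containing an $r$-plane form the only component of this codimension, and every other component has codimension at least $2d^r/r!-O_n(d^{r-1})$.

For $r\le n/2$ the same holds within the space of smooth hypersurfaces. For $r>n/2$ the smooth members of $\Sigma_r$ have codimension at least $d^{r+1}/C_n'$ for a constant $C'_n$, and this order of magnitude is attained if $r<n$.
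\end{theorem}

This is an analogue for entire curves of the theorems of Green, Voisin and Otwinowska on the largest components of Noether--Lefschetz loci \cite{green,voisinNL,otw}. The case $r=1$ is a Zariski version, in large degree, of the codimension formula of \cite{ghx1}. We also obtain

\begin{corollary}\label{corD}
Let $d$ be large in terms of $n$.
\begin{enumerate}
\item Outside a Zariski closed subset of $R_d\setminus\{0\}$ of codimension at least $\binom{d+2}2-3(n-1)$, Brody hyperbolicity is a Zariski open condition, and $\Exc(X_F)$ is a finite union of rational and elliptic curves.
\item If the coefficients of $F\in R_d\setminus\{0\}$ generate a field of transcendence degree $\dim R_d-c$ over $\QQ$, then $H_{\Exc(X_F)}(d)\le C_nc$.
\end{enumerate}
\end{corollary}

Our constant $C_n$ is far from polynomial in $n$, so for $c>0$ Theorem \ref{thmB} has content only when $d$ is very large. The ideal statement would have $1+o(1)$ in place of $C_n$. We prove this when $c=O(d^r)$ for the $r$-dimensional part of $E$ (Proposition \ref{prop:top}), but not in general. Nor do we prove the GGL conjecture for every smooth hypersurface.

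We follow the strategy of Siu \cite{siu} and \cite{dmr}, which has its origin in work of Clemens, Ein and Voisin (see \cite{voisin}). One constructs a negatively twisted jet differential and differentiates it along vector fields of low pole order. There are two obstacles to doing this in a special family.

First, the known vector fields \cite{merker,darondeau} are not tangent to $S$. We observe that it suffices to move $F$ in the directions $A\cdot U$, where $U$ is a space of monomials whose dimension is bounded independently of $d$, and $A$ is any form of a suitable small degree. The tangency of $A\cdot U$ to $S$ is then a system of $O(c)$ linear conditions on $A$. Similar spaces of monomials appear in \cite{brotbek}.

Second, a jet differential on $X$ may vanish to very high order along a component $Z$ of the exceptional locus. We therefore construct it only over a component of $X\cap V$, where $V\supseteq Z$ is found by comparing the Hilbert function of $Z$ at several scales. This $V$ has so few moduli that it can be held fixed while $F$ moves, and it is so close to $Z$ that a multiplicity estimate holds.

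Jets and the passage to the generic member of a family are set up in \S\ref{sec:jets}. The jet differential is constructed in \S\ref{sec:morse} and the vector fields in \S\ref{sec:fields}. The varieties $V$ are found in \S\ref{sec:hilbert}. Theorems \ref{thmA} and \ref{thmB} are proved in \S\ref{sec:proof}, and their consequences in \S\ref{sec:components}.

\section{Jet differentials}\label{sec:jets}

From now on
\[N=n+1,\qquad k=2n .\]
We work over an algebraically closed field of characteristic zero, with homogeneous coordinates $x_0,\dots,x_N$, and $R_e$ denotes the forms of degree $e$ over that field. We write $F_a=\partial F/\partial x_a$ and $X=X_F$. For a closed set $Z$, let $\hat Z$ be its affine cone with the origin removed. If $Z\subseteq X$, let $Z^\circ\subseteq Z$ be the open set where $dF\ne0$.

\subsection{Jets on the affine cone}
A \emph{jet} is a truncated series $x(\eps)=x^{(0)}+x^{(1)}\eps+\dots+x^{(k)}\eps^k$ of vectors with $N+1$ entries, such that $x^{(0)}\neq0$. All identities involving $\eps$ are taken modulo $\eps^{k+1}$. The jet is \emph{regular} if $x^{(0)}\wedge x^{(1)}\ne0$. Writing $F(x(\eps))=\sum F^{(j)}\eps^j$, we have for $j\ge1$
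\begin{equation}\label{eq:Fj}
F^{(j)}=\sum_aF_a(x^{(0)})\,x_a^{(j)}+\bigl(\text{a polynomial in }x^{(0)},\dots,x^{(j-1)}\bigr).
\end{equation}
Each variable $x_a^{(j)}$ is given \emph{degree} $1$ and \emph{weight} $j$.

For $Z\subseteq X$ closed, let $J(Z)$ be the closure, in the space of jets, of the set of those with $[x^{(0)}]\in Z^\circ$ and $F(x(\eps))=0$. These jets are based on $Z$ but need not be tangent to it. A \emph{jet differential of degree $e$ over $Z$} is a regular function on $J(Z)$ which is homogeneous of degree $e$.

Where $F_a\ne0$, the equations $F^{(j)}=0$ can be solved for the $x_a^{(j)}$. There $J(Z)$ is a product of $\hat Z$ with the affine space of the \emph{free variables} $x_b^{(j)}$, $b\ne a$, $j\ge1$. By induction on $j$,
\begin{equation}\label{eq:elim}
F_a^{2j-1}x_a^{(j)}\ \text{ is a polynomial in $x^{(0)}$ and the free variables.}
\end{equation}

\subsection{The vanishing theorem}
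Our jet differentials need not descend to the jets of $X$, so we adapt the proof of the fundamental vanishing theorem \cite{gg,dem,sy}.

\begin{lemma}\label{lem:vanish}
Over $\CC$, let $f$ be a transcendental entire curve in $Z$ which meets $Z^\circ$. Every jet differential $P$ of degree $-e<0$ over $Z$ vanishes on the jets $\tilde f(t+\eps)$ of all local lifts $\tilde f$ of $f$ to $\hat Z$.
\end{lemma}

\begin{proof}
The unipotent group of series $1+u_1\eps+\dots+u_k\eps^k$ acts on $J(Z)$ by multiplication. The translates of $P$ span a finite-dimensional representation, and the elements vanishing on all the jets in question form a subrepresentation. If the lemma fails, the quotient has a nonzero fixed vector, represented by some $P_1$. Then
\[\psi(t)=|P_1(\tilde f(t+\eps))|\cdot\|\tilde f(t)\|^e\]
is independent of the lift and is not identically zero.

Using a global lift $(f_0,\dots,f_N)$ and Jensen's formula, we see that the mean of $\log\psi$ on $|t|=r$ is at least $eT_f(r)-O(1)$, where $T_f$ is the characteristic function. Using instead, at each $t$, the lift in which the largest coordinate is identically $1$, we get
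\[\psi\le C\Bigl(1+\sum_{\varphi}\sum_{j=1}^k|\varphi^{(j)}/\varphi|\Bigr)^C,\]
where $\varphi$ runs over the ratios of nonzero coordinates $f_a$. The lemma on the logarithmic derivative gives $T_f(r)=O(\log r+\log T_f(r))$ outside a set of finite measure. This is impossible for transcendental $f$.
\end{proof}

\begin{definition}
An irreducible subvariety $Z\subseteq X$ is \emph{excluded} if there are finitely many jet differentials of negative degree over $Z$ with no common zero among the regular jets over some nonempty open subset of $Z^\circ$.
\end{definition}

\subsection{The generic member of a family}\label{subsec:generic}
Let $S$ be a family of codimension $c$ defined over an algebraically closed field $K_0\subseteq\CC$. We take the closure defining $\cale_S$ in the $K_0$-Zariski topology, which can only enlarge it. Let $K$ be an algebraic closure of $K_0(S)$, let $F$ be the generic point of $S$, regarded as a form over $K$, and let $E_K\subseteq X$ be the fibre of $\cale_S$ over $F$.

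The ideal of $E_K$ is defined over $K_0(S)$. Spreading out a basis of its degree $d$ part shows that $H_E(d)\le H_{E_K}(d)$ for all fibres $E$ over a nonempty $K_0$-open subset of $S$. So it is enough to study $E_K$.

\begin{lemma}\label{lem:generic}
Every irreducible component $Z$ of $E_K$ has positive dimension and is not excluded.
\end{lemma}

\begin{proof}
Suppose that $Z$ is excluded. Choose a form $B\notin I_Z$ which vanishes on the other components of $E_K$ and on the complement in $Z$ of the open set in the definition. After shrinking $S$, the components, the jet differentials and $B$ extend over a finite \'etale cover $S'\to S$. By Chevalley's theorem we may assume that their stated properties hold in every fibre.

Let $f$ be an entire curve in the fibre over $s'\in S'(\CC)$. We claim that $B$ vanishes on $f$. Replacing $f$ by $f\circ\exp$, we may assume that $f$ is transcendental. If the claim fails, then $f$ lies in the fibre of $Z$, and at a general point its jet is regular and has $B\ne0$. This contradicts Lemma \ref{lem:vanish}.

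Shrinking $S$ again, write $B=\sum\beta_lB_l$, where the $\beta_l$ are a basis of $\calo_{S'}$ over $\calo_S$ and the $B_l$ are forms over $S$. As the cover is \'etale, each $B_l$ vanishes on all entire curves, and hence on $\cale_S$. So $B\in I_Z$, a contradiction. If $Z$ is a point, the claim holds for any $B$ vanishing on the other components, and we conclude in the same way.
\end{proof}

A $K_0$-derivation $\partial$ of $K$ acts on forms through their coefficients, and is determined by $\partial F$. The forms $\partial F$ make up the tangent space
\[T\subseteq R_d\]
of $S$ at $F$, a $K$-subspace of codimension $c$. Sections \ref{sec:morse}--\ref{sec:hilbert} take place over $K$.

\section{Jet differentials from intersection theory}\label{sec:morse}

Given an integer $\ell\ge1$, define $p$ and $g$ by
\begin{equation}\label{eq:pg}
p=\Bigl\lfloor\frac{d-k}{\ell}\Bigr\rfloor-N,\qquad g=d-k-\ell p,\qquad\text{so that}\quad N\ell\le g<(N+1)\ell .
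\end{equation}
We shall always assume that
\begin{equation}\label{eq:small}
32n(g+k)\le d .
\end{equation}
Put $y_i=x_i^\ell$. Let $Q$ be the span of the monomials of degree $k$ involving at most two variables, and let
\[U=\sum_{|I|=p}Q\,y^I\subseteq R_{d-g}.\]
Since $\dim Q=N+1+\binom{N+1}2(k-1)\le N^3$, we have
\begin{equation}\label{eq:dimU}
\dim U\le N^3\binom{N+p}{N}.
\end{equation}

As in \cite{dmr,bk,cadorel}, sections come from the algebraic Morse inequality. It states that if $L,L'$ are nef $\QQ$-divisors on a projective variety of dimension $D$ and $L^D>D\,L^{D-1}L'$, then $L-L'$ is big \cite[Theorem 2.2.15]{laz}. We need a result which is uniform in the subvariety over which the jets are based. The form $A$ below serves only to control the singularities of $X$.

\begin{proposition}\label{prop:exist}
Let $Y\subseteq X$ be irreducible of positive dimension, with $Y^\circ\ne\emptyset$. Suppose that $A\in R_g\setminus I_Y$ satisfies $A\cdot U\subseteq T$. Then for some $m\ge1$ there is a nonzero jet differential over $Y$ of weight $m$ and degree
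\[-m\Bigl(\frac d{4n^3}-1\Bigr).\]
\end{proposition}

\begin{proof}
For $0\le j\le k$, let $J_j$ be the closure of the set of jets over $Y^\circ$ with $F^{(1)}=\dots=F^{(j)}=0$. It is irreducible, and $J_k=J(Y)$. The functions of degree zero on $J_j$ form a sheaf of algebras on $Y$, graded by weight. Let $\calp_j$ be its relative Proj. Thus $\calp_0$ is a weighted projective bundle over $Y$, and $\calp_j$ has codimension one in $\calp_{j-1}$.

Let $u$ be the $\QQ$-Cartier class of $\calo(1)$ and $h$ the pullback of the hyperplane class. Functions of weight $m$ and degree $e$ give sections of $mu+eh$, and they give all sections when $m$ is large and divisible. The class $L=u+h$ is nef, because for $m$ divisible by $k!$ the monomials $(x_a^{(j)})^{m/j}(x_b^{(0)})^{m-m/j}$ generate $mL$.

The divisor of $F^{(j)}$ on $\calp_{j-1}$ has class $jL+(d-j)h$. Its cycle is $\lambda_j\calp_j+\Gamma_j$, where $\lambda_j>0$ and $\Gamma_j$ is effective and lies over $Y\setminus Y^\circ$. We claim that
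\begin{equation}\label{eq:vertical}
\Gamma_j\le\operatorname{div}A .
\end{equation}
It suffices to compare orders along each prime divisor $\Gamma$ of the normalisation of $J_{j-1}$ which lies over $Y\setminus Y^\circ$. The affine space with coordinates $x^{(j)},\dots,x^{(k)}$ is a direct factor of $J_{j-1}$, and $\Gamma$ is pulled back from the other factor. Hence \eqref{eq:Fj} gives $\ord_\Gamma F^{(j)}\le\min_a\ord_\Gamma F_a$.

Choose $i$ with $\ord_\Gamma x_i^{(0)}=0$, and a derivation $\partial$ with $\partial F=Ax_i^ky_i^p$. The local ring of $\Gamma$ is essentially smooth over $K$, so $\partial$ extends to it. Differentiating the equation $F(x^{(0)})=0$ gives
\[(Ax_i^ky_i^p)(x^{(0)})=-\sum_aF_a(x^{(0)})\,\partial x_a^{(0)}.\]
Therefore $\min_a\ord_\Gamma F_a\le\ord_\Gamma A$, which proves \eqref{eq:vertical}.

By \eqref{eq:small} and \eqref{eq:vertical}, every monomial $\Omega$ of the appropriate degree in $L$ and $h$ satisfies
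\[\Bigl(L+\Bigl(1-\frac1{32n}\Bigr)\frac dj\,h\Bigr)\Omega\cdot\calp_{j-1}\ \le\ \frac{\lambda_j}j\,\Omega\cdot\calp_j\ \le\ \Bigl(L+\frac dj\,h\Bigr)\Omega\cdot\calp_{j-1}.\]
Put $\nu_i=L^{\dim\calp_0-i}h^i\cdot\calp_0$. These numbers are nonnegative, positive for $i=\dim Y$, and zero for $i>\dim Y$. Let $e_i$ be the elementary symmetric functions of $1,\frac12,\dots,\frac1k$, let $\lambda=\prod_j(\lambda_j/j)$, and let $D=\dim\calp_k$. Iterating the last inequalities, and using $\dim Y\le n$, we get
\[\lambda\,L^D\cdot\calp_k\ge\frac{31}{32}\sum_{i=1}^nd^ie_i\nu_i>0,\qquad \lambda\,L^{D-1}h\cdot\calp_k\le\sum_{i=1}^nd^{i-1}e_{i-1}\nu_i .\]
For $1\le i\le n$ we have
\[ie_i\ge e_{i-1}\sum_{j=n}^{2n}\frac1j\ge\frac{2(n+1)}{3n}\,e_{i-1}.\]
Also $D=\dim Y+kN-1<(n+1)(2n+1)\le\frac52n(n+1)$. Since $\frac{31}{32}\cdot\frac4{15}>\frac14$, it follows that on $\calp_k$
\[L^D>D\,\frac d{4n^3}\,L^{D-1}h .\]
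So $L-\frac d{4n^3}h$ is big, and a nonzero section of a large divisible multiple is the required jet differential.
\end{proof}

\section{Slanted vector fields tangent to a family}\label{sec:fields}

\subsection{Envelopes}
\begin{definition}
Let $Z\subseteq\PP^N$ be irreducible, and let $s_1,\dots,s_\rho\in I_Z$ be forms whose differentials are independent at the generic point of $Z$. The unique component $V\supseteq Z$ of their common zero set is called an \emph{envelope} of $Z$, with equations $s_i$. We allow $\rho=0$ and $V=\PP^N$.
\end{definition}

Put $\Delta=\sum(\deg s_i-1)$. Adjoin the row $(\partial/\partial x_a)_a$ to the Jacobian matrix of the $s_i$ and take the minors of size $\rho+1$. This gives polynomial vector fields $v_b=\sum_av_{b,a}\,\partial/\partial x_a$ with coefficients of degree $\Delta$. They annihilate the $s_i$, and they generate the kernel of the Jacobian matrix wherever its rank is $\rho$.

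We shall use the following consequence of the Leibniz rule. Suppose that some elements of a prime ideal $\mathfrak p$ generate it after localisation at $\mathfrak p$. Then any derivation which maps these elements into $\mathfrak p$ preserves $\mathfrak p$. In particular the $v_b$ act on functions on $\hat V$.

The directions in $S$ along which $V$ does not move form the subspace
\[T_V=\{\partial F:\ \partial s_i\in I_V\text{ for all }i\}\subseteq T .\]
If all $s_i$ have degree at most $\delta$, then
\begin{equation}\label{eq:TV}
\dim T/T_V\le N\,H_V(\delta).
\end{equation}
The aim of this section is the following criterion.

\begin{proposition}\label{prop:criterion}
Let $Z\subseteq X$ be irreducible of positive dimension, and let $V$ be an envelope of $Z$. Suppose that $A\in R_g\setminus I_Z$ satisfies $A\cdot U\subseteq T_V$.
\begin{enumerate}
\item The forms $s_1,\dots,s_\rho,F$ are the equations of an envelope $Y$ of $Z$.
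\item Let $\kappa=g+4k-3+\Delta$. Suppose that $M\ge0$ is such that $\ord_Z\sigma\le Me/d$ for all $e$ and all nonzero $\sigma\in H^0(Y,\calo(e))$. If
\[(2M+1)\kappa<\frac d{4n^3}-1,\]
then $Z$ is excluded.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (1)]
Choose $\partial F\in A\cdot U$ outside $I_Z$, and extend $\partial$ to the function field of $\hat Z$. Let $z$ be the generic point of $\hat Z$. Differentiating $s_i(z)=0$ and $F(z)=0$ gives $ds_i(\partial z)=0$ and $dF(\partial z)=-(\partial F)(z)\ne0$. So $dF$ is independent of the $ds_i$ at $z$.
\end{proof}

\subsection{Construction of the vector fields}
Fix two coordinates, say $x_0$ and $x_1$, and put $W=x_0^{(0)}x_1^{(1)}-x_1^{(0)}x_0^{(1)}$. The map $\ev\colon q\mapsto q(x(\eps))$, from binary forms of degree $k$ in $x_0,x_1$ to truncated series, is given by a square matrix with entries of degree $k$ in the jet variables.

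\begin{lemma}\label{lem:interp}
The matrix $W^{2k-1}\ev^{-1}$ has polynomial entries, of degree $3k-2$.
\end{lemma}

\begin{proof}
Where $x_0^{(0)}\ne0$, put $z(\eps)=x_1(\eps)/x_0(\eps)$ and $\zeta=z(\eps)-z(0)=z_1\eps+\cdots$. Here $z_1=W/(x_0^{(0)})^2$. The map $\ev$ sends the basis $x_0^{k-j}(x_1-z(0)x_0)^j$ to $x_0(\eps)^k\zeta^j$. In the expansion of $\eps^i$ in powers of $\zeta$, the coefficient of $\zeta^j$ has denominator dividing $z_1^{2j-i}$, for $1\le i\le j$. So the matrix is regular where $x_0^{(0)}\ne0$, and by symmetry where $x_1^{(0)}\ne0$. The remaining locus has codimension two.
\end{proof}

\begin{lemma}\label{lem:fields}
Under the hypotheses of Proposition \ref{prop:criterion}, there are finitely many $K_0$-derivations $\theta_l$ of $\calo_{J(Y)}$, each homogeneous of degree at most $\kappa$, with the following property. Let $\gamma\in J(Y)$ be a regular jet based at a point where $A\neq0$ and $ds_1,\dots,ds_\rho,dF$ are independent. Then every $K$-linear derivation of the local ring $\calo_\gamma$ is an $\calo_\gamma$-linear combination of the $\theta_l$.
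\end{lemma}

\begin{proof}
We treat the jets with $W\ne0$; the lemma follows by repeating the construction for every pair of coordinates. By a \emph{relation} we mean a collection $(w,u)=(w_a,u_I)$ of truncated series, whose coefficients are functions of the jet, such that
\[\sum_aw_aF_a(x(\eps))+\sum_{|I|=p}u_I\,y^I(x(\eps))=0 .\]
To a relation we attach the derivation $\theta=\Theta(w,u)$ defined by
\[\theta(x(\eps))=W^{2k-1}A(x(\eps))\,w,\qquad \theta F=A\sum_I\bigl(W^{2k-1}\ev^{-1}u_I\bigr)\,y^I .\]
The second expression is a combination of elements of $A\cdot U\subseteq T_V$ whose coefficients are functions of the jet. It means that $\theta$ acts on $K$ as the corresponding combination of derivations $\partial$. The map $\Theta$ is linear over functions, and by construction $\theta$ annihilates $F(x(\eps))$.

By \eqref{eq:pg}, every monomial $x^\alpha$ of degree $d-1$ has $\sum_i\lfloor\alpha_i/\ell\rfloor\ge p$. So we can write $F_a=\sum_IG_{a,I}y^I$ with forms $G_{a,I}$ of degree $g+k-1$. Substituting $x(\eps)$ gives a relation $r_a$, in which $w$ is the $a$th unit vector and $u_I=-G_{a,I}(x(\eps))$. The identities $y_i\cdot(y_{i'}y^{I'})=y_{i'}\cdot(y_iy^{I'})$, for $|I'|=p-1$, give relations $r'$ with $w=0$. We let the $\theta_l$ be the images under $\Theta$ of
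\begin{equation}\label{eq:list}
\eps^jr_a\ \ (1\le j\le k),\qquad \eps^jr'\ \ (0\le j\le k),\qquad \sum_av_{b,a}(x^{(0)})\,r_a .
\end{equation}
By Lemma \ref{lem:interp} these are derivations of the polynomial ring in the jet variables. Their degrees are $g+4k-3$, $\ell+3k-2$ and $\kappa$ respectively. Each annihilates the $F^{(j)}$ and maps $s_i(x^{(0)})$ into the ideal generated by $I_V$. The $F^{(j)}$ and the $s_i$ generate the ideal of $J(Y)$ at its generic point, so the $\theta_l$ act on $\calo_{J(Y)}$.

Now let $\xi$ be a $K$-linear derivation of $\calo_\gamma$, and put
\[w=\xi(x(\eps))\big/\bigl(W^{2k-1}A(x(\eps))\bigr).\]
Then $(w,0)$ is a relation over $\calo_\gamma$, and $\xi=\Theta(w,0)$. The constant term of $w$ is annihilated by the $ds_i$, so it is a combination of the $v_b$. Hence $\sum_aw_ar_a$ is an $\calo_\gamma$-linear combination of the relations \eqref{eq:list}.

The difference $(w,0)-\sum_aw_ar_a$ is a relation among the $y^I(x(\eps))$ alone. Some $y_i(x(\eps))$ is a unit, and by subtracting multiples of the $r'$ we can remove every term except the one involving $y_i^p$. That term must then vanish too. So $(w,0)$ is a combination of the relations \eqref{eq:list}.
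\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}(2)]
Let $P$ be the jet differential over $Y$ given by Proposition \ref{prop:exist}, of weight $m$. Choose $a$ with $F_a\notin I_Z$. On each standard chart of $\hat Y$, the function $P$ is a polynomial in $x^{(1)},\dots,x^{(k)}$ with regular coefficients. By \eqref{eq:elim}, $F_a^{2m}P$ is therefore a polynomial in the free variables whose coefficients are regular on all of $\hat Y$. Its total degree in those variables is at most $m$.

Let $\sigma\ne0$ be the coefficient of a monomial of top degree. Then $\sigma\in H^0(Y,\calo(e))$ with $e\le2md$, so $\sigma$ vanishes to order at most $2Mm$ at a general point of $Z$. Up to a constant, $\sigma$ is a derivative of $F_a^{2m}P$ of order at most $m$. Hence $P$ vanishes to order at most $(2M+1)m$ at every jet $\gamma$ over a nonempty open subset of $Z$.

We may assume that Lemma \ref{lem:fields} applies to the regular jets over this subset. At such a jet, a product of $\mu$ derivations over $K$ is an $\calo_\gamma$-linear combination of products of at most $\mu$ of the $\theta_l$. So one of the functions
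\[\theta_{l_1}\cdots\theta_{l_\mu}P,\qquad 0\le\mu\le(2M+1)m,\]
is nonzero at $\gamma$. There are finitely many of these, and by hypothesis they have negative degree. Their restrictions to $J(Z)$ exclude $Z$.
\end{proof}

\section{Hilbert functions and multiplicities}\label{sec:hilbert}

\subsection{Estimates for Hilbert functions}
The following three estimates are weak forms of results of Macaulay, Chardin \cite{chardin} and Chardin--Philippon \cite{cp}. We include the short proofs. Recall that the Hilbert function of a reduced closed set is nondecreasing.

\begin{lemma}\label{lem:hilbert}
Let $V\subseteq\PP^N$ be closed and let $1\le\delta\le\delta'$ be integers.
\begin{enumerate}
\item $H_V(\delta')\le(\delta'/\delta)^NH_V(\delta)$.
\item If $V$ is irreducible, then $H_V(\delta)\le(N+1)\deg V\cdot\delta^{\dim V}$.
\item If $V$ is an envelope with equations of degree at most $\delta$, then $H_V((N+1)\delta)\ge\deg V\cdot\delta^{\dim V}/N!$.
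\end{enumerate}
\end{lemma}

\begin{proof}
(1) Replace $I_V$ by an initial ideal. Multiplying a monomial $x^\alpha$ of degree $\delta$ by $x_i$ with probability $(\alpha_i+1)/(\delta+N+1)$ takes the uniform distribution in degree $\delta$ to that in degree $\delta+1$. Hence $H_V(\delta)/\binom{N+\delta}N$ is nonincreasing, and (1) follows.

(2) For $V$ reduced of pure dimension $v$ we have $h^0(V,\calo(\delta))\le\deg V\binom{\delta+v}v$. This follows by induction on $v$, restricting to a general hyperplane and using $h^0(V,\calo(-1))=0$ for $v>0$. Moreover $\binom{\delta+v}v\le(v+1)\delta^v$.

(3) Take a general linear projection $V\to\PP^v$, where $v=N-\rho$. A general fibre consists of $\deg V$ points of an affine space of dimension $\rho$, and they are simple common zeros of the $s_i$. For such a point $z$, write $s_i=\sum_jm_{ij}(t)(t_j-z_j)$ with $\deg m_{ij}<\delta$. Then $\det(m_{ij})$ is nonzero at $z$ and vanishes at the other common zeros. This gives $\deg V$ forms of degree $N\delta$ which are independent on the fibre, and hence over the function field of $\PP^v$. Multiplying them by the monomials of degree $\delta$ on $\PP^v$ gives $\deg V\binom{\delta+v}{v}$ independent forms on $V$.
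\end{proof}

\subsection{Adapted envelopes}
\begin{definition}
Let $\alpha\ge1$ be real and $\delta\ge1$ an integer. An envelope $V$ of $Z$ is \emph{$\alpha$-adapted at scale $\delta$} if its equations have degree at most $\delta$ and
\[\deg V\cdot\delta^{\dim V}\le\alpha H_Z(\delta).\]
\end{definition}

The next proof uses the pigeonhole argument familiar from zero estimates and from Faltings' product theorem \cite{faltings}.

\begin{lemma}\label{lem:mult}
If $V$ is $\alpha$-adapted at scale $\delta$, then every nonzero $\sigma\in H^0(V,\calo(e))$ satisfies
\[\ord_Z\sigma\le(N+1)^{2N+1}\alpha\,\frac e\delta .\]
\end{lemma}

\begin{proof}
Let $\mu=\ord_Z\sigma$. We may assume that $\mu\ge1$ and $e\le\mu\delta$. We work on the open subset of $V$ where the $ds_i$ are independent. For $0\le i\le N$, the locus where $\ord\sigma>i\mu/(N+1)$ is a proper closed subset containing the generic point of $Z$. Choose components of these loci with closures $Z_0\supseteq\dots\supseteq Z_N\supseteq Z$. Two consecutive ones coincide, say $Z'=Z_i=Z_{i+1}$. Let $q\ge1$ be the codimension of $Z'$ in $V$.

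The derivatives of $\sigma$ of order at most $i\mu/(N+1)$ along the fields $v_b$ have $Z'$ as a component of their common zero set. They vanish to order at least $\mu/(N+1)$ along $Z'$, and their degrees are at most $e+N\mu\delta\le(N+1)\mu\delta$. Raise all the degrees to $(N+1)\mu\delta$ using a linear form outside $I_{Z'}$. Then $\sigma$ and $q-1$ general linear combinations of these derivatives meet properly along $Z'$. The intersection multiplicity is at least the product of the orders \cite[\S12.4]{fulton}, so B\'ezout's inequality gives
\[\Bigl(\frac\mu{N+1}\Bigr)^q\deg Z'\le e\,\bigl((N+1)\mu\delta\bigr)^{q-1}\deg V .\]
By Lemma \ref{lem:hilbert}(2),
\[H_Z(\delta)\le(N+1)\deg Z'\cdot\delta^{\dim Z'}\le(N+1)^{2q}\,\frac e{\mu\delta}\,\deg V\cdot\delta^{\dim V},\]
and the lemma follows from adaptedness.
\end{proof}

Approximations of a variety at a prescribed degree also occur in Walsh's work on the polynomial method \cite{walsh}. We need equations which are transversal along $Z$.

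\begin{proposition}\label{prop:adapted}
There is $\alpha=\alpha(N)$ such that every irreducible $Z\subseteq\PP^N$ has an $\alpha$-adapted envelope at every scale $\delta$.
\end{proposition}

\begin{proof}
Suppose that $V$ is $\beta$-adapted at a scale $\nu\le\delta$, where $\beta\ge N!(N+1)^N$. To begin with we can take $V=\PP^N$ and $\nu=1$. Increase $\nu$ one unit at a time. If $V$ remains $\beta$-adapted up to $\nu=\delta$, we stop. Otherwise the first failure gives $\nu\le\delta$ with
\[\beta H_Z(\nu)<\deg V\cdot\nu^{\dim V}\le2^N\beta H_Z(\nu).\]
By Lemma \ref{lem:hilbert}(1) and (3), $H_Z((N+1)\nu)<H_V((N+1)\nu)$. So some form of degree $(N+1)\nu$ vanishes on $Z$ but not on $V$. By Lemma \ref{lem:mult} its order along $Z$ in $V$ is bounded in terms of $\beta$ and $N$. Differentiating along the $v_b$, we obtain a form $s$ of order exactly one and degree at most $C\nu$, where the integer $C\geq1$ depends only on $\beta$ and $N$.

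Put $\beta'=(2C)^N\beta$. If $C\nu>\delta$, then $V$ is $\beta'$-adapted at scale $\delta$, and we stop. Otherwise we add $s$ to the equations. The new envelope has dimension $\dim V-1$ and degree at most $C\nu\deg V$, so it is $\beta'$-adapted at scale $C\nu\le\delta$, and we repeat the argument. The dimension can drop at most $N$ times.
\end{proof}

If $\dim Z\ge1$ and $\delta\le\delta'$, then Lemma \ref{lem:hilbert}(2), applied to an adapted envelope at scale $\delta'$, gives
\begin{equation}\label{eq:growth}
H_Z(\delta)\le(N+1)\,\alpha\,\frac\delta{\delta'}\,H_Z(\delta').
\end{equation}

\section{Proof of Theorems \ref{thmA} and \ref{thmB}}\label{sec:proof}

We keep the notation of \S\ref{subsec:generic}.

\subsection{Proof of Theorem \ref{thmA}}\label{subsec:A}
Let $S$ be a family of irreducible forms with $E_K=X$. Take $\ell=\lfloor d/36n^4\rfloor\geq d/72n^4$. Then $g+k\le4n\ell$, so \eqref{eq:small} holds. We apply Proposition \ref{prop:criterion} with $Z=Y=X$ and $V=\PP^N$, so that $\Delta=M=0$ and
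\[\kappa+1\le(n+2)\ell+8n-3<9n\ell\le\frac d{4n^3}.\]
By Lemma \ref{lem:generic}, $X$ is not excluded. Since $I_X$ contains no nonzero form of degree $g$, no nonzero $A\in R_g$ satisfies $A\cdot U\subseteq T$. Thus $\dim R_g\le c\dim U$. Using \eqref{eq:dimU}, $N^3\le3^N$ and $N+p\le d/\ell$, we find
\[c\ge\Bigl(\frac{N\ell^2}{3d}\Bigr)^N\ge\Bigl(\frac{Nd}{3\cdot72^2\,n^8}\Bigr)^N>\Bigl(\frac d{(4n)^7}\Bigr)^{n+1}.\]
This applies to every component $S$ of the closure of the set of irreducible $F$ with $\Exc(X_F)=X_F$. \qed

\subsection{The choice of scales}
We first prove Theorem \ref{thmB} for $d$ large in terms of $n$. Let $\alpha$ be as in Proposition \ref{prop:adapted}. Starting from $B_0=1$, define successively for $0\le i<N$
\begin{align*}
M_i&=(N+1)^{2N+2}\alpha^2(2B_i)^N, & D_i&=\lceil24n^3N(2M_i+1)\rceil,\\
u_i&=N^3\binom{N+2D_i}N, & B_{i+1}&=2^{N+2}N(N+1)^2\alpha^2u_iD_i .
\end{align*}
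These numbers depend only on $n$. Put $\delta_i=\lfloor d/B_i\rfloor$. Let $g_i$ and $U_i$ be given by \S\ref{sec:morse} for $\ell=\lfloor d/D_i\rfloor$. For large $d$ we have $g_i\ge d/2D_i$ and $\dim U_i\le u_i$, and also
\begin{equation}\label{eq:cost}
g_i+4k+N\delta_{i+1}\le\frac{3Nd}{D_i}\le\frac d{8n^3(2M_i+1)}.
\end{equation}
In particular \eqref{eq:small} holds. The space
\[\cala_i=\{A\in R_{g_i}:\ A\cdot U_i\subseteq T\}\]
has codimension at most $u_ic$ in $R_{g_i}$. We show that on each component of $E_K$ one of these spaces is small.

\begin{lemma}\label{lem:component}
For each component $Z$ of $E_K$ there is $i<N$ such that the image of $\cala_i$ in $R_{g_i}/(I_Z)_{g_i}$ has dimension at most $2^{-N-1}H_Z(g_i)$.
\end{lemma}

\begin{proof}
For $0\le i\le N$ let $V_i$ be an $\alpha$-adapted envelope of $Z$ at scale $\delta_i$. Their dimensions lie between $1$ and $N$, so $\dim V_i=\dim V_j=v$ for some $i<j$. Put $V=V_j$ and $\delta=\delta_j\le\delta_{i+1}$. From
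\[\deg V\cdot\delta^v\le\alpha H_Z(\delta)\le\alpha H_{V_i}(\delta)\le(N+1)\alpha\deg V_i\cdot\delta^v\]
and the adaptedness of $V_i$ we obtain
\begin{equation}\label{eq:degV}
\deg V\cdot d^v\le(N+1)\alpha^2(2B_i)^NH_Z(d).
\end{equation}

We claim that every $A\in R_{g_i}$ with $A\cdot U_i\subseteq T_V$ vanishes on $Z$. Otherwise Proposition \ref{prop:criterion}(1) gives an envelope $Y$ of dimension $v-1$ and degree at most $d\deg V$. By \eqref{eq:degV}, it is $(N+1)\alpha^2(2B_i)^N$-adapted at scale $d$. By Lemma \ref{lem:mult} and \eqref{eq:cost}, Proposition \ref{prop:criterion}(2) applies with $M=M_i$. So $Z$ is excluded, contrary to Lemma \ref{lem:generic}.

By the claim, the image of $\cala_i$ has dimension at most $u_i\dim T/T_V$. By \eqref{eq:TV}, Lemma \ref{lem:hilbert}(2) and \eqref{eq:growth}, this is at most
\[u_iNH_V(\delta)\le u_iN(N+1)\alpha H_Z(\delta)\le u_iN(N+1)^2\alpha^2\,\frac\delta{g_i}\,H_Z(g_i).\]
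Since $\delta/g_i\le2D_i/B_{i+1}$, the lemma follows.
\end{proof}

\subsection{Summing over the components}
Fix $i$, and let $E_i$ be the union of the components of $E_K$ for which Lemma \ref{lem:component} holds with this $i$. Write $g=g_i$ and $g'=\lfloor g/2\rfloor$. Choose components $Z_1,Z_2,\dots$ of $E_i$, together with forms $G_l\in R_{g'}$ vanishing on $Z_1,\dots,Z_{l-1}$ but not on $Z_l$, for as long as this is possible. When the process stops, $\bigcup Z_l$ and $E_i$ have the same ideal in degree $g'$. Hence
\[H_{E_i}(g')\le\sum_lH_{Z_l}(g).\]

Let $L_l\subseteq R_{g-g'}$ be a complement to the ideal of $Z_l$. Restricting successively to $Z_1,Z_2,\dots$ shows that the sum $L=\sum G_lL_l$ is direct and injects into $\bigoplus_lR_g/(I_{Z_l})_g$. Lemma \ref{lem:hilbert}(1) and Lemma \ref{lem:component} now give
\[\dim L\ge2^{-N}\sum_lH_{Z_l}(g),\qquad\dim(L\cap\cala_i)\le2^{-N-1}\sum_lH_{Z_l}(g).\]
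Therefore
\[u_ic\ge\codim\cala_i\ge2^{-N-1}H_{E_i}(g')\ge2^{-N-1}(g'/d)^NH_{E_i}(d).\]
The ratio $d/g'$ is bounded in terms of $n$. Summing over $i$ gives $H_{E_K}(d)\le C_nc$, which proves Theorem \ref{thmB} for large $d$.

\subsection{The remaining degrees}
Finitely many $d$ remain for each $n$. For these, the case $c\ge1$ is covered by enlarging $C_n$.

For $c=0$ we use the following theorem of Riedl and Yang \cite[\S2]{ry}. Suppose that for each $m$ we have a closed subset $\cale^{(m)}$ of the space of pointed hypersurfaces of degree $d$ and dimension $m$. Suppose also that a pointed hypersurface belongs to $\cale^{(m+1)}$ whenever it has a hyperplane section in $\cale^{(m)}$. If $\cale^{(m)}$ is a proper subset, then $\cale^{(m-j)}$ has codimension at least $j+1$.

The sets $\cale_S$ of the full families satisfy the hypothesis. Indeed they are invariant under changes of coordinates, and restriction of forms to a hyperplane is a linear surjection, so taking preimages under it commutes with closure. If $d\ge36(2n-1)^4$, then $\cale^{(2n-1)}$ is proper by \S\ref{subsec:A}. So $\cale^{(n)}$ has codimension at least $n$, and $E_K$ is finite. By Lemma \ref{lem:generic} it is empty. This completes the proof of Theorem \ref{thmB}. \qed

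\section{The largest components}\label{sec:components}

We now work over $\CC$. A reduced closed set $Z$ of pure dimension $r\le n$ and degree $e$ projects birationally onto a hypersurface in $\PP^{r+1}$. Hence
\begin{equation}\label{eq:lower}
H_Z(d)\ge\binom{d+r+1}{r+1}-\binom{d+r+1-e}{r+1},
\end{equation}
where the last term is read as zero if $e>d$.

\begin{proposition}\label{prop:top}
Fix $b>0$ and $1\le r\le n$, and let $d$ be large in terms of $n$ and $b$. If $S$ is a family of codimension $c\le bd^r$, then the general fibre $E$ of $\cale_S$ has dimension at most $r$. The degree $e$ of its $r$-dimensional part satisfies
\[e\,\frac{d^r}{r!}\le c+O_{n,b}(d^{r-1}).\]
\end{proposition}

\begin{proof}
Theorem \ref{thmB} gives $H_E(d)\le C_nbd^r$. A variety of dimension greater than $r$ imposes at least $\binom{d+r+1}{r+1}$ conditions, so $\dim E\le r$. The right side of \eqref{eq:lower} is nondecreasing in $e$, and for fixed $e$ it equals $ed^r/r!+O(d^{r-1})$. So $e$ is bounded in terms of $n$ and $b$.

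The reduced cycles of dimension $r$ and degree $e$ in $\PP^N$ therefore depend on $O_{n,b}(1)$ parameters. By \eqref{eq:lower}, the hypersurfaces containing one of them form a constructible set of codimension at least $ed^r/r!-O_{n,b}(d^{r-1})$. This set contains an open subset of $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $\Pi_r$ be the closed irreducible set of hypersurfaces containing an $r$-plane. Since an $r$-plane is covered by lines, $\Pi_r\subseteq\Sigma_r$.

The hypersurfaces containing $\Lambda=\{x_{r+1}=\dots=x_N=0\}$ have equations $\sum_{i>r}x_iG_i$. The tangent space at $\Lambda$ to their scheme of $r$-planes consists of the linear syzygies of the $G_i|_\Lambda$. There are none for $G_i=x_0^{2i}x_1^{d-1-2i}$. So the incidence variety is generically finite over $\Pi_r$, and
\[\codim\Pi_r=\binom{d+r}r-(r+1)(N-r).\]

Let $S$ be a component of $\Sigma_r$ of codimension at most $2d^r$. The members with $\dim\Exc(X_F)\ge r$ are dense in $S$, so in Proposition \ref{prop:top} we have $e\ge1$. If $e=1$, then $S=\Pi_r$. Otherwise $\codim S\ge2d^r/r!-O_n(d^{r-1})$. This proves the first part.

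If $r\le n/2$, then general $G_i$ have no common zero on $\Lambda$, so $\Pi_r$ contains smooth hypersurfaces by Bertini's theorem. If $r>n/2$, the Lefschetz theorem shows that every $r$-dimensional subvariety of a smooth hypersurface has degree divisible by $d$. By \eqref{eq:lower} and Theorem \ref{thmB}, a component of $\Sigma_r$ with smooth members then has
\[C_nc\ge\binom{d+r+1}{r+1}-1 .\]
Finally let $r<n$. The hypersurfaces whose equation is independent of $x_0$ on $\{x_{r+2}=\dots=x_N=0\}$ contain a cone of dimension $r$. They form a linear family of codimension less than $\binom{d+r+1}{r+1}$, which contains the smooth form $x_0^{d-1}x_N+x_1^d+\dots+x_N^d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
(1) Put $c_2=\codim\Pi_2=\binom{d+2}2-3(n-1)$. Remove $\Sigma_2$ and the components of $\Sigma_1$ of codimension at least $c_2$. Outside $\Sigma_2$ the exceptional locus is a finite union of curves. Each is dominated by $\CC$, and so has geometric genus at most one.

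It remains to show that a component $S$ of $\Sigma_1$ of codimension less than $c_2$ has no hyperbolic member. Apply Proposition \ref{prop:top} with $r=2$. Since $S\not\subseteq\Pi_2$, we get $e=0$, so the general fibre of $\cale_S$ is a curve, of some degree $e_0$. A dense subset of $S$ therefore consists of hypersurfaces containing a curve of geometric genus at most one and degree at most $e_0$. This is a closed condition, by the properness of the spaces of stable maps, so it holds on all of $S$.

(2) Apply Theorem \ref{thmB} to the smallest $\overline\QQ$-subvariety containing $F$. It has codimension $c$, and $F$ lies in each of its nonempty open subsets defined over $\overline\QQ$.
\end{proof}

\end{document}
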